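# The Benjamin–Ono scattering transform is a homeomorphism on $L^2(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wu constructed the Fokas–Ablowitz scattering data of the Benjamin–Ono equation for potentials in a weighted $L^2$ space, and left the inverse problem open. We define the data for every real $u\in L^2(\mathbb R)$ and prove that the scattering map is a homeomorphism onto an explicit space. No smallness, decay or genericity is assumed. We also prove that the classical data determine the potential in Wu's class. Finally, we prove soliton resolution for all $L^2$ initial data. The radiation carries a gauge factor, and scattering to a free wave fails generically.

## 1. Introduction

We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\langle f,h\rangle=\int f\bar h$, $\|\cdot\|=\|\cdot\|_{L^2}$ and $D=-i\partial_x$. The projections onto the Hardy spaces $L^2_+$ and $L^2_-$ are $\Pi$ and $\Pi_-$. The Benjamin–Ono equation is
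$$u_t=\partial_x(|D|u-u^2).\tag{BO}$$
It is globally well posed in the space $L^2_{\mathbb R}$ of real square-integrable functions; see [KLV].

For $u\in L^2_{\mathbb R}$ put
$$q=\Pi u,\qquad g(x)=e^{i\int_0^xu},\qquad Lf=Df-\Pi(uf),\qquad m(\cdot,k)=1+(L-k)^{-1}q .$$
The operator $L=L_u$ is self-adjoint on $H^1_+=H^1\cap L^2_+$, with essential spectrum $[0,\infty)$. Its negative eigenvalues $\lambda_1<\lambda_2<\cdots$ are simple. Let $N\in\{0,1,\dots,\infty\}$ be their number, let $P_j$ be the eigenprojections, and set $\phi_j=-iP_jq$. The phase constants $\gamma_j$ are defined by the expansion (see §2)
$$m(x,k)=\frac{i\phi_j(x)}{\lambda_j-k}+(x+\gamma_j)\phi_j(x)+O(k-\lambda_j),\qquad \operatorname{Im}\gamma_j=\frac1{2|\lambda_j|}.\tag{1.1}$$

### Previous results

*The direct problem.* Fokas and Ablowitz [FA] introduced the scattering transform formally. Wu [W2] constructed the Jost solutions and the reflection coefficient $\beta$ when $(1+|x|)^su\in L^2$ for some $s>1/2$. Blackstone, Gassot, Gérard and Miller [BGGM] proved the eigenfunction expansion for decaying potentials. Eigenfunctions of unweighted potentials are treated in [BKV1, BKV2, GG]. Pan and Tian proved that the positive spectrum is purely absolutely continuous and simple for $u\in H^s$, $s>-1/2$ [PT1]. They also constructed the classical Jost solutions for $u\in H^s\cap L^1$ [PT2].

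*The inverse problem.* Coifman and Wickerhauser [CW] treated small decaying potentials. For large potentials on the line, the results I know concern the reflectionless case. Sun [S] proved bijectivity for finitely many solitons, and Pan and Tian [PT2] realized every summable infinite sequence of eigenvalues with arbitrary centres. The periodic problem was solved by Gérard and Kappeler [GK].

*Long-time behaviour.* Soliton resolution is known for weighted data [GGM, PT1], integrable data [PT2] and infinite-order multisolitons [GG]. For general $L^2$ data, Badreddine, Killip and Vişan [BKV2] proved convergence on moving windows of fixed width.

### Results

**Theorem 1.** Let $u\in L^2_{\mathbb R}$. For each $\lambda>0$, the bounded solutions of
$$D\psi-\Pi(u\psi)=\lambda\psi\tag{1.2}$$
form a one-dimensional space. Exactly one of them, $\psi(\cdot,\lambda)$, satisfies $e^{-i\lambda x}\overline{g(x)}\psi(x,\lambda)\to1$ as $x\to+\infty$.

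The map $\Pi f\mapsto\langle f,\psi(\cdot,\lambda)\rangle$, $f\in C_c^\infty(\mathbb R)$, extends to a partial isometry $\mathcal F$ of $L^2_+$ onto $L^2((0,\infty),d\lambda/2\pi)$. Its initial space is the range of $1_{(0,\infty)}(L)$, and $\mathcal FL=\lambda\mathcal F$. The function $b=\mathcal Fq$ satisfies
$$\tfrac12\|u\|^2=\frac1{2\pi}\int_0^\infty|b|^2\,d\lambda+2\pi\sum_j|\lambda_j|.\tag{1.3}$$

In Wu's class, $\beta=ie^{i\int_0^\infty u}\,b$ (see §5).

Let $\mathcal D$ be the set of all $d=(b,(\lambda_j,\gamma_j)_{j\le N})$, $0\le N\le\infty$, such that
$$b\in L^2(0,\infty),\qquad \lambda_1<\lambda_2<\dots<0,\qquad \sum_j|\lambda_j|<\infty,\qquad \operatorname{Im}\gamma_j=\frac1{2|\lambda_j|}.$$
We give $\mathcal D$ the metric induced by
$$d\mapsto\big(b,(|\lambda_j|e^{i\arctan\operatorname{Re}\gamma_j})_j\big)\in L^2\times\ell^1,$$
padding finite sequences with zeros. Thus $d_n\to d$ means that $b_n\to b$ in $L^2$, $(\lambda^n_j)_j\to(\lambda_j)_j$ in $\ell^1$, and $\gamma_j^n\to\gamma_j$ for each $j\le N$.

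**Theorem 2 (main theorem).** The map $\mathcal S:u\mapsto(b,(\lambda_j,\gamma_j))$ is a homeomorphism of $L^2_{\mathbb R}$ onto $\mathcal D$.

**Theorem 3.** Let $s>1/2$. Two real potentials with $(1+|x|)^su\in L^2$ and the same Fokas–Ablowitz data $(\beta,(\lambda_j,\gamma_j))$ are equal.

For $f\in L^2(0,\infty)$ write $\check f(x)=\frac1{2\pi}\int_0^\infty f(\lambda)e^{i\lambda x}d\lambda$.

**Theorem 4.** Let $u(t)$ solve (BO) with $u(0)=u_0\in L^2_{\mathbb R}$, and let $\mathcal Su_0=(b,(\lambda_j,\gamma_j))$.

(a) There are unimodular numbers $\vartheta(t)$ such that
$$\mathcal Su(t)=\big(\vartheta(t)e^{it\lambda^2}b,\ (\lambda_j,\gamma_j+2\lambda_jt)\big).$$

(b) For every finite $J\le N$,
$$\lim_{t\to+\infty}\Big\|\Pi u(t)-\sum_{j\le J}\frac{i}{x+\gamma_j+2\lambda_jt}-\vartheta(t)e^{i\int_0^xu(t,y)dy}\,e^{itD^2}\check b\Big\|^2=2\pi\sum_{j>J}|\lambda_j|.$$

(c) The set of $u_0$ for which $e^{-itD^2}\Pi u(t)$ converges weakly as $t\to+\infty$ is meagre in $L^2_{\mathbb R}$.

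Since $u=2\operatorname{Re}\Pi u$, part (b) is soliton resolution in the global $L^2$ norm. Negative times follow from the symmetry $u(t,x)\mapsto u(-t,-x)$.

**What is new.** To my knowledge Theorems 2–4 are new. I do not treat distributional potentials. Theorem 1 is preparatory: the spectral type it implies is in [PT1], whose proof also uses a gauge conjugation, a flux identity and a tail estimate.

The gauge $g$ goes back to Tao [T]. Equations (4.1)–(4.2) below are those of [FA]. Reconstruction through the shift semigroup follows ideas of [GK, S, G], and the use of conserved norms to obtain strong convergence follows [GK, GGM]. The main new ingredients are a boundary condition at $\lambda=\infty$, which replaces the Fokas–Ablowitz condition at $\lambda=0$, and the bilinear identity of Lemma 4.3.

## 2. Preliminaries

On $L^2_+$ we have $\|(D+\kappa)^{-1}f\|_\infty\le(2\pi\kappa)^{-1/2}\|f\|$. Hence $(L_u-k)^{-1}:L^2_+\to H^1_+$ is norm-continuous in $(u,k)$ off the spectrum. For fixed nonreal $k$, it is bounded uniformly for $u$ in bounded sets.

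We need Wu's identity [W1, BKV1]:
$$L\varphi=\lambda\varphi\quad\Longrightarrow\quad|\langle\varphi,q\rangle|^2=-2\pi\lambda\|\varphi\|^2.\tag{2.1}$$
Here is a proof. Put $w=u\varphi\in L^1\cap L^2$. Then $\hat w(0)=\langle\varphi,q\rangle$, and $(\xi-\lambda)\hat\varphi=\hat w$ for $\xi>0$. If $\lambda=0$, then $\hat\varphi\in L^2$ forces $\hat w(0)=0$. If $\lambda\ne0$, use $(D-u-\lambda)\varphi=-\Pi_-w\perp e^{i\eta x}\varphi$ for $\eta>0$. The symmetry of $D-u$ gives
$$\eta\langle\varphi,e^{i\eta x}\varphi\rangle=\langle\varphi,e^{i\eta x}\Pi_-w\rangle=\frac1{2\pi}\int_0^\eta\hat\varphi(\xi)\overline{\hat w(\xi-\eta)}\,d\xi .$$
Dividing by $\eta$ and letting $\eta\to0$ proves (2.1).

Consequently there are no positive eigenvalues, the negative ones are simple, $\|\phi_j\|^2=2\pi|\lambda_j|$, and $q\perp\ker L$.

*Remark.* Our proofs allow $\ker L\neq0$. This case does occur, although [BKV2, Prop. 3.1] as stated excludes it. Take $\frac12<\alpha<\frac34$ and
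$$\varphi=(x+i)^{-\alpha},\qquad n=|\varphi|^2,\qquad u=\frac{\alpha}{1+x^2}+\frac{|D|n}{2n}.$$
Since $|D|n=O(x^{-2})$, we have $u\in L^2_{\mathbb R}$ and $(D-u)\varphi=(x-i)^\alpha D\Pi_-n\in L^2_-$. So $L\varphi=0$. Nothing below depends on this example.

We use the following published facts. For decaying $u$, let $m_e(\cdot,\lambda)$ be the bounded solution of (1.2) asymptotic to $e^{i\lambda x}$ at $+\infty$. Write $m_\pm=m(x,\lambda\pm i0)$.

* **(K1)** [W1; W2, §§2, 4]. For $u\in C_c^\infty$, the expansion in (1.1) holds for some $\gamma_j\in\mathbb C$, and
$$\lambda(\partial_\lambda-ix)m_e=-\tfrac1{2\pi}\Big(\int um_e\,dy\Big)m_-.$$
* **(K2)** [BGGM, Thm. 26]; see also [PT2, Lemma 5.4]. For $u,f\in C_c^\infty$ and $\chi\in C_c(0,\infty)$, the eigenfunction expansion gives
$$\langle\chi(L)\Pi f,\Pi f\rangle=\tfrac1{2\pi}\int\chi\,|\langle f,m_e\rangle|^2d\lambda.$$
* **(K3)** [W2, §§4, 5]. Let $(1+|x|)^su\in L^2$ with $s>1/2$. Then $m_+-m_-=\beta m_e$. Moreover $m$ has no poles near $k=0$, and for each $x$ the limits $\lim_{k\to0}m(x,k)$ and $\lim_{\lambda\downarrow0}m_e(x,\lambda)$ are finite and equal.

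The Laurent coefficients of $m$ at $\lambda_j$ are contour integrals, so they depend continuously on $u\in L^2_{\mathbb R}$, uniformly in $x$. Since $\phi_j\ne0$, the expansion (1.1) extends to all $u$ by density, and $\gamma_j$ is continuous in $u$.

To compute $\operatorname{Im}\gamma_j$, let $X^*$ be the operator $i\partial_\xi$ on $\{f\in L^2_+:\hat f\in H^1(0,\infty)\}$. Then
$$X^*f=xf+\frac{\hat f(0+)}{2\pi i},\qquad\operatorname{Im}\langle X^*f,f\rangle=-\frac{|\hat f(0+)|^2}{4\pi}.\tag{2.2}$$
The function $(x+\gamma_j)\phi_j-1$ is the reduced resolvent applied to $q$. It therefore lies in $L^2_+$ and is orthogonal to $\phi_j$. Hence $\hat\phi_j(0+)=-2\pi i$ and $\gamma_j\|\phi_j\|^2=-\langle X^*\phi_j,\phi_j\rangle$. This gives $\operatorname{Im}\gamma_j=1/(2|\lambda_j|)$.

## 3. The direct problem

### Proof of Theorem 1

*A Fredholm equation.* Let $A=(\lambda-D)^{-1}\Pi_-$. This operator is self-adjoint and maps $L^2$ to $H^1$. Given $\psi\in L^\infty$, define $r$ and $a$ by
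$$r=A(u\psi),\qquad\psi=r+e^{i\lambda x}ga.$$
Since $(D-\lambda)r=-\Pi_-(u\psi)$, equation (1.2) is equivalent to
$$a'=ie^{-i\lambda x}\bar g\,ur.\tag{3.1}$$
The right side is integrable. So for any bounded solution, $p=e^{-i\lambda x}\bar g\psi$ belongs to $Y=C[-\infty,\infty]$. With $v=ug$, the solutions with $p(+\infty)=c$ are exactly those of $p=c+Kp$, where
$$Kp=\bar gK_0p-i\int_x^\infty\bar v\,K_0p\,dy,\qquad\widehat{K_0p}(\xi)=|\xi|^{-1}1_{\xi<-\lambda}\,\widehat{vp}(\xi).$$

We have $\|K_0\|_{Y\to H^1}\le C_\lambda\|v\|$. If $v\in C_c$, then $K_0:Y\to L^2$ factors through a Hilbert–Schmidt operator. It is also norm-continuous in $\lambda$, because $\|\widehat{vp}\|_\infty\le\|v\|_1\|p\|_\infty$. By density and the inequality $\|f\|_\infty^2\le\|f\|\|f'\|$, the map $K_0:Y\to L^2\cap C_0$ is compact and norm-continuous in $(v,\lambda)\in L^2\times(0,\infty)$.

If $u_n\to u$ in $L^2$, then $g_n\to g$ locally uniformly. Hence $v_n\to v$ in $L^2$, and multiplication by $\bar g_n$ converges strongly on $C_0$. Therefore $K$ is compact on $Y$ and norm-continuous in $(u,\lambda)$.

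*The kernel of $1-K$.* For any bounded solution, (3.1) gives $(|a|^2)'=2\operatorname{Re}(ir\,\overline{u\psi})$. Its integral vanishes because $A$ is self-adjoint. Thus
$$|p(-\infty)|=|p(+\infty)|.\tag{3.2}$$
If $p=Kp$, then $a(\pm\infty)=0$, and so
$$|\psi(x)|\le|r(x)|+\int_{|y|\ge|x|}|ur|.$$
Put
$$s(R)=\sup_{|x|\ge R}|\psi|,\qquad\varepsilon(R)=\|u\|_{L^2(|x|\ge R)},\qquad\eta(R)=\frac1R+\int_{|y|\ge R}\frac{|u|}{|y|}.$$
By Hardy's inequality, $\eta\in L^2(1,\infty)$. The convolution kernel of $A$ is $O(1/|x|)$, since its symbol has bounded variation. Splitting $u\psi$ at $|y|=R/2$ gives
$$s(R)\le C\varepsilon(R/2)\,s(R/2)+C\eta(R)\int_{|y|\le R}|u\psi|.$$
Let $1\le R_0<R_1$ and $S=\|s\|_{L^2(R_0,R_1)}$. For $R\le R_1$, the last integral is at most $C(R_0)+2\varepsilon(R_0)S$. Taking $L^2(R_0,R_1)$ norms, we get
$$S\le C'(R_0)+C\varepsilon(R_0/2)S,$$
with $C$ independent of $R_0$ and $R_1$. Fix $R_0$ large and let $R_1\to\infty$. Then $\psi\in L^2$. By (1.2), $\psi\in H^1_+$, and (2.1) gives $\psi=0$.

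So $1-K$ is invertible. This proves the first assertion and shows that $p=(1-K)^{-1}1\in Y$ is continuous in $(u,\lambda)$. Since $\|K\|\le\|u\|(2\pi\lambda)^{-1/2}+\|u\|^2/\lambda$, we also have
$$e^{-i\lambda x}\psi(x,\lambda)\to g(x)\qquad(\lambda\to\infty).\tag{3.3}$$

*Diagonalization.* For $u\in C_c^\infty$ we have $\psi=e^{i\int_0^\infty u}m_e$. By the continuity just proved and norm-resolvent convergence, (K2) holds for every $u\in L^2_{\mathbb R}$ with $\psi$ in place of $m_e$.

Hence $\mathcal F$ is a partial isometry with the stated initial space, and $\mathcal F^*\chi\mathcal F=\chi(L)$ for bounded Borel functions $\chi$ vanishing on $(-\infty,0]$. Expanding $\|\mathcal F\chi(L)f-\chi\mathcal Ff\|^2$ shows that $\mathcal F\chi(L)=\chi\mathcal F$.

If $F$ is orthogonal to the range of $\mathcal F$, it follows that $F\,\overline{\langle f,\psi\rangle}=0$ a.e. for each $f\in C_c^\infty$. Each $\lambda$ has a neighbourhood on which some $\langle f,\psi\rangle$ does not vanish, so $F=0$. Finally, (1.3) follows from $\|\phi_j\|^2=2\pi|\lambda_j|$ and $q\perp\ker L$. ∎

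**Proposition 3.1.** The map $\mathcal S$ is continuous.

*Proof.* Let $u_n\to u$. Each eigenvalue converges (with padding by zeros), and so does each $\gamma_j$, $j\le N$. For $f\in C_c^\infty$, $\mathcal F_n\Pi f\to\mathcal F\Pi f$ locally uniformly. The $\mathcal F_n$ are contractions, so $b_n\to b$ in $L^2_{\rm loc}(0,\infty)$. Thus $(b_n,(2\pi|\lambda^n_j|^{1/2})_j)$ converges weakly in $L^2\oplus\ell^2$. By (1.3) the norms converge to the norm of the limit, so the convergence is strong. ∎

### Notation for the whole spectrum

Given $d\in\mathcal D$, put
$$\Sigma=(0,\infty)\cup\{\lambda_j\},\qquad\mu=\frac{d\lambda}{2\pi}\Big|_{(0,\infty)}+\sum_j\frac{\delta_{\lambda_j}}{2\pi|\lambda_j|}.$$
Extend $b$ to $\Sigma$ by $b(\lambda_j)=2\pi i|\lambda_j|$. Then $\|b\|_{L^2(\mu)}^2$ is the right side of (1.3), and the measure $b\mu$ has mass $i$ at each $\lambda_j$.

If $d=\mathcal Su$, set $\psi(x,\lambda_j)=\phi_j(x)$. By Theorem 1, the formula
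$$WF(x)=\int F(\lambda)\psi(x,\lambda)\,d\mu(\lambda),$$
initially for $F$ compactly supported in $\Sigma$, defines a unitary map $W:L^2(\mu)\to(\ker L)^\perp$. It satisfies $LW=W\lambda$ and $Wb=q$. Since $(L-i)^{-1}$ maps $L^2_+$ to $L^\infty$, duality gives
$$\sup_x\big\|\psi(x,\cdot)/(1+|\lambda|)\big\|_{L^2(\mu)}\le C(\|u\|).\tag{3.4}$$
The formula for $WF$ therefore holds pointwise whenever $(1+|\lambda|)F\in L^2(\mu)$. In particular,
$$m(x,k)=1+\int\frac{b(\lambda)\psi(x,\lambda)}{\lambda-k}\,d\mu(\lambda).\tag{3.5}$$

## 4. The linear problem in the spectral variable

Fix $d\in\mathcal D$, $x\in\mathbb R$ and $c,h\in\mathbb C$. Let $\Psi$ be a function on $\Sigma$, locally absolutely continuous on $(0,\infty)$, with $\Psi/(1+|\lambda|)\in L^2(\mu)$. Put
$$M(k)=c+\int\frac{b\Psi}{\lambda-k}\,d\mu,\qquad\Theta(\lambda)=e^{-i\lambda x}\Psi(\lambda).$$
The boundary values $M_\pm=M(\lambda\pm i0)$ exist in $L^2_{\rm loc}(0,\infty)$, and $M_+-M_-=ib\Psi$.

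We say that $\Psi$ *solves $P(d,x)$ with constants $(c,h)$* if
$$\lambda(\partial_\lambda-ix)\Psi=-\tfrac1{2\pi}\bar b\,M_-\quad\text{a.e. on }(0,\infty),\tag{4.1}$$
$$c+\int_{\Sigma\setminus\{\lambda_j\}}\frac{b\Psi}{\lambda-\lambda_j}\,d\mu=(x+\gamma_j)\Psi(\lambda_j)\quad\text{for all }j,\tag{4.2}$$
$$\lim_{\lambda\to\infty}\Theta(\lambda)=h.\tag{4.3}$$
We write $[\Psi]=|c|+|h|+\|\Psi/(1+|\lambda|)\|_{L^2(\mu)}$.

**Lemma 4.1.** Let $d$ range over a set on which $\sum|\lambda_j|$ is bounded and the functions $|b|$ are precompact in $L^2(0,\infty)$. For each $\delta>0$ there is $C$, independent of $d$ and $x$, such that every solution satisfies
$$\|\Theta\|_{L^\infty(\delta,\infty)}+\|M_--c\|_{L^2(\delta,\infty)}\le C[\Psi],$$
$$\int_\Omega|\Theta'|\le C[\Psi]\,\|b\|_{L^2(\Omega)}\qquad\text{for measurable }\Omega\subset(\delta,\infty).$$
In particular, if $[\Psi]$ is bounded, the functions $\Theta$ are precompact in $C[\delta,\infty]$.

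*Proof.* Cover $[\delta,\infty)$ by finitely many sets $\{\chi=1\}$. We choose each $\chi$ smooth, with values in $[0,1]$, supported in $[\delta/2,\infty)$, constant near $+\infty$, and such that
$$\varepsilon^2:=\int_{\operatorname{supp}\chi}|b|^2d\lambda\le\pi\delta/2$$
for all our data. With $\Pi_-$ acting in $\lambda$,
$$\chi\,(M_--c)=-i\Pi_-(\chi b\Psi)+\int\frac{\chi(\lambda)-\chi(\nu)}{\nu-\lambda}\,b(\nu)\Psi(\nu)\,d\mu(\nu).\tag{4.4}$$
For $\lambda>0$ and $\nu\in\Sigma$, the last kernel is bounded by $C(1+\lambda)^{-1}(1+|\nu|)^{-1}$. Hence
$$\|\chi(M_--c)\|\le\varepsilon\|\chi\Theta\|_\infty+C[\Psi].$$
By (4.1), $|\Theta'|=|b||M_-|/(2\pi\lambda)$. Therefore
$$\|\chi\Theta\|_\infty\le\|(\chi\Theta)'\|_1\le C[\Psi]+\frac{\varepsilon}{\pi\delta}\|\chi(M_--c)\|\le C[\Psi]+\tfrac12\|\chi\Theta\|_\infty .$$
The left side is finite by (4.3), so the first estimate follows. The second follows from Cauchy–Schwarz, and precompactness from Arzelà–Ascoli. ∎

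**Lemma 4.2.** Let $d_n\to d$ and $h_n\to h$. Let $\Psi_n$ solve $P(d_n,x)$ with constants $(1,h_n)$, and suppose $[\Psi_n]$ is bounded. Then $P(d,x)$ has a solution $\Psi$ with constants $(1,h)$ such that, along a subsequence, $\Psi_n\to\Psi$ locally uniformly on $(0,\infty)$, $\Psi_n(\lambda_j^n)\to\Psi(\lambda_j)$ for $j\le N$, and $M_n\to M$ on $\mathbb C\setminus\mathbb R$.

*Proof.* By Lemma 4.1 we may assume that $\Theta_n$ converges uniformly on each $[\delta,\infty)$. We may also assume that each bounded sequence $\Psi_n(\lambda^n_j)$, $j\le N$, converges. The limit satisfies (4.3), and it satisfies the weighted bound by Fatou's lemma.

Consider the measures $b_n\Psi_n\mu_n/(1+|\lambda|)$. By Cauchy–Schwarz, their total variation on $\{|\lambda|<\delta\}\cup\{\lambda>1/\delta\}$ tends to zero with $\delta$, uniformly in $n$. So they converge to $b\Psi\mu/(1+|\lambda|)$ against bounded continuous functions. This gives $M_n\to M$. It also gives (4.2), because $\lambda_j^n$ stays uniformly isolated in $\Sigma_n$. By (4.4), $M_{n,-}\to M_-$ in $L^2_{\rm loc}$, so (4.1) passes to the limit. ∎

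For $u\in C_c^\infty$, (K1) and (3.3)–(3.5) show that
$$\psi(x,\cdot)\text{ solves }P(\mathcal Su,x)\text{ with constants }(1,g(x))\text{ and }M=m(x,\cdot).\tag{4.5}$$
By Proposition 3.1, Lemma 4.2 and the continuity of $\psi$ in $u$, statement (4.5) holds for every $u\in L^2_{\mathbb R}$.

**Lemma 4.3 (bilinear identity).** Let $\Psi_1,\Psi_2$ solve the same problem $P(d,x)$, with constants $(c_1,h_1)$ and $(c_2,h_2)$. Then
$$E(k):=M_1(k)\overline{M_2(\bar k)}+2\pi k\int\frac{\Psi_1\overline{\Psi_2}}{(\lambda-k)^2}\,d\mu=c_1\bar c_2-h_1\bar h_2+\frac{\rho(\Psi_1,\Psi_2)}k,\tag{4.6}$$
where $\rho$ is a Hermitian form given by
$$\rho(\Psi_1,\Psi_2)=\lim_{\epsilon\downarrow0}\,i\epsilon\,M_1(i\epsilon)\overline{M_2(-i\epsilon)}.\tag{4.7}$$

*Proof. No jump on $(0,\infty)$.* The first term of $E$ has boundary values in $L^1_{\rm loc}$, with jump
$$M_{1+}\overline{M_{2-}}-M_{1-}\overline{M_{2+}}=ib\Psi_1\overline{M_{2-}}+i\bar b\,\overline{\Psi_2}M_{1-}.$$
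The second term has distributional jump $2\pi i\lambda(\Psi_1\overline{\Psi_2})'$. By (4.1) the two jumps cancel. So $E$ extends holomorphically across $(0,\infty)$.

*No pole at $\lambda_j$.* Put $s=\lambda_j-k$. By (4.2),
$$M_a(k)=\Psi_a(\lambda_j)(i/s+x+\gamma_j)+O(s).$$
The principal part of the first term of $E$ is therefore $(\Psi_1\overline{\Psi_2})(\lambda_j)\,(s^{-2}+2s^{-1}\operatorname{Im}\gamma_j)$. That of the second is $-(\Psi_1\overline{\Psi_2})(\lambda_j)\,(s^{-2}+|\lambda_j|^{-1}s^{-1})$. They cancel. Thus $E$ is holomorphic on $\mathbb C\setminus\{0\}$.

*Growth.* We have $(1+|\lambda|)/|\lambda-k|\le2(1+|k|)/|\operatorname{Im}k|$, so
$$|E(k)|\le C(1+|k|)^3|\operatorname{Im}k|^{-2}.$$
Apply the sub-mean-value inequality to $|E|^{1/4}$ on the disc of radius $|k|/2$ about $k$. This gives $|E(k)|\le C(1+|k|)^3|k|^{-2}$. Hence $E$ is a linear combination of $k,1,k^{-1},k^{-2}$.

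*Coefficients.* As $k\to-\infty$ we have $M_a\to c_a$, and by (4.3) the second term of $E$ tends to $-h_1\bar h_2$. As $k=i\epsilon\to0$, dominated convergence gives $kM_a(\pm k)\to0$ and $k^2\int\Psi_1\overline{\Psi_2}(\lambda-k)^{-2}d\mu\to0$. This proves (4.6) and (4.7).

Exchanging $\Psi_1$ and $\Psi_2$ replaces $E(k)$ by $\overline{E(\bar k)}$, so $\rho$ is Hermitian. ∎

We record two consequences. First,
$$c=0\ \text{ and }\ \rho(\Psi,\Psi)\le0\quad\Longrightarrow\quad[\Psi]\le C(d)\,|h|.\tag{4.8}$$
To see this, choose $2\pi\kappa=\|b\|^2_{L^2(\mu)}+1$, so that $-\kappa<\inf\Sigma$. Put $Z=\|\Psi/(\lambda+\kappa)\|_{L^2(\mu)}^2$. At $k=-\kappa$, (4.6) gives
$$2\pi\kappa Z\le|M(-\kappa)|^2+|h|^2\le\|b\|_{L^2(\mu)}^2Z+|h|^2.$$
Thus $Z\le|h|^2$.

Second, suppose that $N<\infty$ and that the limits $M_a(0-)$ and $\Psi_a(0+)$ exist and are finite. Letting $k\uparrow0$ in (4.6) gives
$$\rho(\Psi_1,\Psi_2)=0,\qquad M_1(0-)\overline{M_2(0-)}-\Psi_1(0+)\overline{\Psi_2(0+)}=c_1\bar c_2-h_1\bar h_2.\tag{4.9}$$

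## 5. Uniqueness

**Proposition 5.1.** The map $\mathcal S$ is injective.

*Proof.* We first show that $\rho(\psi(x,\cdot),\psi(x,\cdot))\le0$ for every $u$ and $x$. For $u\in C_c^\infty$ this quantity vanishes, by (K3) and (4.9). Then (4.6) reads, for large $\kappa$,
$$|m(x,-\kappa)|^2=2\pi\kappa\int\frac{|\psi(x,\lambda)|^2}{(\lambda+\kappa)^2}\,d\mu .$$
For general $u$, approximation and Fatou's lemma give this relation with "$\ge$". By (4.6), that means $\rho\le0$.

Now let $\mathcal Su_1=\mathcal Su_2=d$, and fix $x$. The Hermitian $2\times2$ matrix with entries $\rho(\psi_a(x,\cdot),\psi_{a'}(x,\cdot))$ has nonpositive diagonal. By (4.7) it is a limit of matrices of rank at most one, so its determinant is zero. It is therefore negative semidefinite.

The difference $\Psi=\psi_1(x,\cdot)-\psi_2(x,\cdot)$ solves $P(d,x)$ with $c=0$ and $h=g_1(x)-g_2(x)$. We have just shown that $\rho(\Psi,\Psi)\le0$. By (4.8), Lemma 4.1 and (4.1),
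$$[\Psi]\le C|h|,\qquad|\Theta(\lambda)-h|\le\frac{\|b\|_{L^2(1,\infty)}\|M_-\|_{L^2(1,\infty)}}{2\pi\lambda}\le\frac{C|h|}\lambda\quad(\lambda\ge1),$$
with $C$ independent of $x$. Hence, uniformly in $x$ and $R>1$,
$$(W_1-W_2)(1_{\lambda<R}\,b)(x)=\int_{\lambda<R}b\Psi\,d\mu=\frac{h(x)}{2\pi}\int_1^Rbe^{i\lambda x}\,d\lambda+O(|h(x)|).$$
Let $R\to\infty$ along a sequence for which both $L^2$ limits hold a.e. With $F=(1_{\lambda>1}b)^\vee\in L^2$, we obtain for a.e. $x$
$$|u_1-u_2|\le2|q_1-q_2|\le2(|F|+C)\,|g_1-g_2|\le2(|F|+C)\Big|\int_0^x|u_1-u_2|\,dy\Big|.$$
Gronwall's inequality gives $u_1=u_2$. ∎

**Proof of Theorem 3.** In Wu's class $u\in L^1$, and $m_e=e^{-i\int_0^\infty u}\psi$. Comparing (K3) with $m_+-m_-=ib\psi$ gives $\beta=ie^{i\int_0^\infty u}b$.

Let $\Psi$ equal $m_e(x,\cdot)$ on $(0,\infty)$ and $\phi_j(x)$ at $\lambda_j$. By (4.5), it solves $P(d,x)$ for $d=(-i\beta,(\lambda_j,\gamma_j))$, with constants $(1,e^{-i\int_x^\infty u})$.

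Apply (4.9) to these solutions for two potentials with the same data. Its hypotheses hold, and the left side of its second identity vanishes, by (K3). Thus $e^{-i\int_x^\infty(u_1-u_2)}=1$ for all $x$, so $u_1=u_2$. ∎

## 6. Properness

The next lemma identifies the scattering data of a potential.

**Lemma 6.1.** Let $u\in L^2_{\mathbb R}$ and $d\in\mathcal D$. Let $\sigma:(0,\infty)\to\mathbb C$ tend to $1$ at infinity. Suppose that for every $x$ the problem $P(d,x)$ has a solution $\Psi_x$ with $M=m(x,\cdot)$ and with $\Psi_x=\sigma\psi(x,\cdot)$ on $(0,\infty)$. Then $\mathcal Su=d$.

*Proof.* Write $b_u$ for the first component of $\mathcal Su$. Each point of $(0,\infty]$ has a neighbourhood on which $|\psi(x,\cdot)|$ is bounded below, for a suitable $x$. So $\sigma$ is locally absolutely continuous. Comparing the jumps of $M$ and $m$ gives $b_u=\sigma b$.

Combining the equations (4.1) for $\Psi_x$ and $\psi(x,\cdot)$, we find
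$$\lambda\sigma'\,\psi(x,\cdot)=-\tfrac1{2\pi}(1-|\sigma|^2)\,\bar b\,m_- .$$
By Lemma 4.1, on each interval $(\delta,\infty)$ we have $|\sigma'|\le\theta|\sigma-1|$ with $\theta$ integrable. Gronwall's inequality, started at infinity, gives $\sigma=1$. Hence $b_u=b$.

Every negative eigenvalue of $L_u$ is a pole of $m(x,\cdot)$ for some $x$, so it is one of the $\lambda_j$ in $d$. Suppose some $\lambda_j$ were not an eigenvalue. Then $\Psi_x(\lambda_j)=0$ for all $x$, and (4.2) would give $m(\cdot,\lambda_j)=0$. This is impossible, since $m(\cdot,\lambda_j)-1\in L^2$. Finally, (4.2) and (1.1) show that the phase constants agree. ∎

**Proposition 6.2.** If $\mathcal Su_n\to d$ in $\mathcal D$, then a subsequence of $u_n$ converges in $L^2$ to some $u$ with $\mathcal Su=d$.

*Proof.* By (1.3) we may assume $u_n\rightharpoonup u$. Then $g_n\to g$ pointwise. Also $u_nf_n\rightharpoonup uf$ in $L^2$ whenever $f_n\to f$ pointwise and boundedly.

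For nonreal $k$, the functions $m_n(\cdot,k)-1$ are bounded in $H^1_+$. Every weak limit point solves $(L_u-k)f=\Pi u$. Hence $m_n(x,k)\to m(x,k)$ pointwise.

By (3.4) and Lemma 4.1, the $\psi_n$ are uniformly bounded on $\mathbb R\times[\delta,\infty)$ and locally equicontinuous in $\lambda$. By (1.2) they are also locally equicontinuous in $x$. So a subsequence converges locally uniformly on $\mathbb R\times(0,\infty)$. For each $\lambda$, the limit is a bounded solution of (1.2) for $u$. By Theorem 1 it equals $\sigma(\lambda)\psi(x,\lambda)$ for some function $\sigma$.

For each $x$, Lemma 4.2 extends this limit to a solution of $P(d,x)$ with constants $(1,g(x))$ and $M=m(x,\cdot)$. By (3.3), $\sigma\to1$ at infinity. Lemma 6.1 now gives $\mathcal Su=d$. By (1.3), $\|u_n\|\to\|u\|$, so the convergence is strong. ∎

## 7. Existence

**Proposition 7.1.** If $N<\infty$ and $b\in C_c^\infty(0,\infty)$, then $d$ lies in the range of $\mathcal S$.

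*Proof.* For such data, every function $M$ of §4 is holomorphic near $0$.

**Step 1: a boundary parameter.** At $x=0$, conditions (4.1) and (4.3) become
$$\Psi(\lambda)=h+\int_\lambda^\infty\frac{\bar bM_-}{2\pi\nu}\,d\nu.$$
Together with (4.2) divided by $\gamma_j$, this is an equation of the form "identity plus compact" on $C[0,\infty]\times\mathbb C^N$. Indeed, the integral has its derivative in $L^2$, supported in $\operatorname{supp}b$.

By (4.8) and (4.9), the equation with $c=h=0$ has only the zero solution. So $P(d,0)$ has a solution $\Psi^\circ$ with constants $(1,1)$. By (4.9), $|\Psi^\circ(0+)|=|M^\circ(0)|$. Choose $\omega$ with
$$|\omega|=1,\qquad\Psi^\circ(0+)=\omega M^\circ(0).\tag{7.1}$$

**Step 2: a model for $X^*$.** Let $\mathcal H=L^2(\mu)$ and $\mathcal H^1=H^1(0,\infty)\oplus\mathbb C^N$. Let $\Lambda$ be multiplication by $\lambda$. For $f\in\mathcal H^1$ put
$$\ell(f)=\int\frac{\bar bf}\lambda\,d\mu,\qquad I(f)=\omega f(0+)-\ell(f).$$
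Let $G_0f=if'$ on $(0,\infty)$ and $G_0f(\lambda_j)=-\gamma_jf(\lambda_j)$. Define
$$Gf(\nu)=G_0f(\nu)+\frac{b(\nu)}{2\pi i}\left[\int'\frac{\overline{b(\lambda)}f(\lambda)}{\lambda(\nu-\lambda+i0)}\,d\mu(\lambda)-\frac{\omega f(0+)}\nu\right].$$
The prime means that an atom at $\lambda=\nu$ is omitted.

The three terms of $G$ contribute to $4\pi\operatorname{Im}\langle Gf,f\rangle$, respectively,
$$-|f(0+)|^2-\sum_j\frac{|f(\lambda_j)|^2}{\lambda_j^2},\qquad-|\ell(f)|^2+\sum_j\frac{|f(\lambda_j)|^2}{\lambda_j^2},\qquad2\operatorname{Re}\big(\omega f(0+)\overline{\ell(f)}\big).$$
For the middle term, symmetrize and use $\lambda^{-1}-\nu^{-1}=(\nu-\lambda)/(\lambda\nu)$. Summing,
$$\operatorname{Im}\langle Gf,f\rangle=-\tfrac1{4\pi}|I(f)|^2.\tag{7.2}$$
For $f\in\mathcal H^1$ of bounded support, the definitions give
$$(G\Lambda-\Lambda G)f=if+\frac{I(f)}{2\pi i}\,b,\qquad I(\Lambda f)=-\langle f,b\rangle.\tag{7.3}$$
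At $\lambda_j$, the term $if$ comes from the omitted atom.

The operator $-iG_0$ generates a contraction semigroup, and $G-G_0$ has $G_0$-bound zero. So $G-iy$ is invertible for large $y>0$. By (7.2) and the Lumer–Phillips theorem, $T_\xi=e^{-i\xi G}$, $\xi\ge0$, is a contraction semigroup.

For $R>0$ beyond the support of $b$, let $\mathcal H_R$ consist of the functions vanishing on $(R,\infty)$. This subspace is invariant under $(G_0-iy)^{-1}$ and contains the range of $G-G_0$. Hence it is invariant under $T_\xi$.

**Step 3: the potential.** For $f\in\mathcal H^1$, define $Vf\in L^2_+$ by $\widehat{Vf}(\xi)=I(T_\xi f)$ for $\xi>0$. By (7.2),
$$\|Vf\|^2=\|f\|_{\mathcal H}^2-\lim_{\xi\to\infty}\|T_\xi f\|_{\mathcal H}^2.$$
Let $f\in\mathcal H^1\cap\mathcal H_R$. Differentiate $T_{\xi-s}\Lambda T_sf$ in $s$ and use (7.3). This gives
$$T_\xi\Lambda f=\Lambda T_\xi f+\xi T_\xi f-\frac1{2\pi}\int_0^\xi I(T_sf)\,T_{\xi-s}b\,ds.\tag{7.4}$$
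Since $\Lambda$ is bounded on $\mathcal H_R$ and $s\mapsto I(T_sf)$ is square integrable, we obtain $\xi\|T_\xi f\|_{\mathcal H}\le C(1+\sqrt\xi)$. Such $f$ are dense, so $T_\xi\to0$ strongly.

Thus $V$ extends to an isometry $\mathcal H\to L^2_+$, with $\widehat{VT_\eta f}(\xi)=\widehat{Vf}(\xi+\eta)$ for $\xi,\eta>0$. By (2.2),
$$VGf=X^*Vf=xVf+\frac{I(f)}{2\pi i}\qquad(f\in\mathcal H^1).\tag{7.5}$$

Define
$$q=Vb,\qquad u=q+\bar q.$$
Apply $I$ to (7.4); the integral converges in the graph norm because $b\in\mathcal H^1$. By (7.3) and the isometry property,
$$I(\Lambda T_\xi f)=-\langle VT_\xi f,q\rangle=-\widehat{\bar q\,Vf}(\xi).$$
The integral in (7.4) contributes $-\widehat{q\,Vf}(\xi)$. Therefore
$$\widehat{V\Lambda f}(\xi)=\xi\,\widehat{Vf}(\xi)-\widehat{u\,Vf}(\xi)\qquad(\xi>0).$$
Test this against elements of $L^2_+$ with compactly supported Fourier transform, which form a core for $L_u$. We get $Vf\in H^1_+$ and $L_uVf=V\Lambda f$. Our functions $f$ form a core for $\Lambda$, so $V$ intertwines the functional calculi of $\Lambda$ and $L_u$.

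**Step 4: its scattering data.** By Theorem 1, $\mathcal FV$ acts on $L^2(0,\infty)$ as an isometry commuting with multiplications. It is therefore multiplication by a unimodular function $\sigma$.

Put $\Psi_x=\sigma\psi(x,\cdot)$ on $(0,\infty)$, and $\Psi_x(\lambda_j)=2\pi|\lambda_j|\,(V1_{\{\lambda_j\}})(x)$. Then $Vf(x)=\int f\Psi_x\,d\mu$ for $f$ in the domain of $\Lambda$. Taking $f=b/(\lambda-k)$ shows that the function $M$ associated with $\Psi_x$ and $c=1$ is $m(x,\cdot)$.

Let $M^\flat$ equal $M_-$ on $(0,\infty)$, and equal the left side of (4.2) at $\lambda_j$. For $f\in\mathcal H^1$ of bounded support, evaluating (7.5) at $x$ gives
$$\int(G_0f-xf)\Psi_x\,d\mu+\frac1{2\pi i}\int\frac{\bar bf}\lambda\,M^\flat\,d\mu=\frac{\omega f(0+)}{2\pi i}\,M(0).$$
The choice $f=1_{\{\lambda_j\}}$ gives (4.2). The choice $f\in C_c^\infty(0,\infty)$ gives (4.1), after changing $\sigma$ on a null set to make it continuous. Integration by parts for general $f$ then gives
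$$\Psi_x(0+)=\omega M(0).\tag{7.6}$$

By (4.1), $e^{-i\lambda x}\Psi_x$ is constant for large $\lambda$. By (3.3), $\sigma$ therefore has a limit $\sigma_\infty$, and $\Psi_x$ solves $P(d,x)$ with constants $(1,\sigma_\infty g(x))$.

Apply (4.9) to $\Psi_0$ and $\Psi^\circ$. By (7.1) and (7.6), it gives $0=1-\sigma_\infty$. Lemma 6.1 now shows that $\mathcal Su=d$. ∎

**Proof of Theorem 2.** The map $\mathcal S$ is continuous and injective by Propositions 3.1 and 5.1. Its range is dense by Proposition 7.1 and closed by Proposition 6.2. Proposition 6.2 and injectivity show that $\mathcal S^{-1}$ is continuous. ∎

The proof is constructive. For the data of Proposition 7.1 it gives $\hat u(\xi)=I(e^{-i\xi G}b)$ for $\xi>0$, and the general inverse is the $L^2$ limit of these potentials.

## 8. Proof of Theorem 4

### (a) Evolution of the data

First let $u_0$, and hence $u(t)$, lie in every $H^n$. Put
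$$Bf=iD^2f-2\partial_x\Pi(uf)+2q_xf.$$
This operator is skew-symmetric on $H^2\cap L^2_+$, and $\partial_tL=[B,L]$, $\partial_tq=Bq$ [W1, KLV]. So $f=(L-k)^{-1}q$ satisfies $\partial_tf=Bf$. Consequently $\langle(L-k)^{-1}q,q\rangle$ is conserved, and so are its poles $\lambda_j$.

Since $B1=0$, we also have $\partial_tm=Bm$. The two Laurent coefficients in (1.1) then give
$$\dot\gamma_j\phi_j=B(x\phi_j)-xB\phi_j=2L\phi_j=2\lambda_j\phi_j .$$

The functions $(\lambda-k)^{-1}$ span a dense subspace of $C_0(\mathbb R)$. So the integrated form of $\partial_tf=Bf$ holds in $H^{-2}$ for $f=\chi(L)q=\frac1{2\pi}\int\chi b\psi\,d\lambda$, where $\chi\in C_c(0,\infty)$.

By (1.2), with $w=\Pi(u\psi)$,
$$B\psi=i\lambda^2\psi+z,\qquad z=i\lambda w-w_x+2q_x\psi.$$
Here $z$ is bounded in $H^1$, locally uniformly in $(t,\lambda)$. Since $\chi$ is arbitrary, for each $x$ we have in $L^2_{\rm loc}(d\lambda)$
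$$b(t)\psi(t,x)-b(0)\psi(0,x)=\int_0^tb(s)\,(i\lambda^2\psi+z)(s,x)\,ds.$$
Multiply by $e^{-i\lambda x}\overline{g(0,x)}$ and let $x\to+\infty$. By (BO), $g(s,x)\overline{g(0,x)}\to\overline{\vartheta(s)}$, where
$$\vartheta(s)=\exp\Big(i\int_0^s(|D|u-u^2)(s',0)\,ds'\Big).$$
Dominated convergence gives $\partial_t(\bar\vartheta b)=i\lambda^2\bar\vartheta b$. This proves (a) for smooth data.

For $u_0\in L^2_{\mathbb R}$, use the continuity of the flow and of $\mathcal S$. For each $t$, pass to a subsequence along which $\vartheta_n(t)$ converges.

### (b) Asymptotics

Let $W_t$ be the operator $W$ of $u(t)$, restricted to $L^2(0,\infty)$. By (a),
$$\Pi u(t)=\sum_ji\phi_j(t)+\vartheta(t)\,W_t(e^{it\lambda^2}b).$$
The sum is orthogonal and $\|\phi_j(t)\|^2=2\pi|\lambda_j|$. It therefore suffices to prove the following limits in $L^2$:
$$\phi_j(t,\cdot-2\lambda_jt)\to(\cdot+\gamma_j)^{-1},\tag{8.1}$$
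$$W_t(e^{it\lambda^2}f)-g(t)\,e^{itD^2}\check f\to0\qquad(f\in L^2(0,\infty)).\tag{8.2}$$

Since $|b(t)|=|b|$, Lemma 4.1 applies uniformly in $t$. So the functions $\Theta_{t,x}=e^{-i\lambda x}\psi(t,x,\cdot)$ form a precompact subset of $C[\delta,\infty]$, with uniformly integrable derivatives. We also use the Riemann–Lebesgue lemma in this form: for fixed $\lambda_0\in\mathbb R$, $\int Fe^{\pm it(\lambda-\lambda_0)^2}d\lambda\to0$, uniformly for $F$ in compact subsets of $L^1$.

*Proof of (8.1).* Fix $y$ and put $x=y-2\lambda_jt$. For each index $l$, the left side of (4.2) is bounded in $t$. If $l\ne j$, then $|x+\gamma_l+2\lambda_lt|\to\infty$, so $\phi_l(t,x)\to0$.

Now consider the integral in (4.2) for the index $j$. The region $|\lambda|<\delta$ contributes a uniformly small amount, by (3.4) and Cauchy–Schwarz. The finitely many remaining atoms contribute $o(1)$. The part over $(\delta,\infty)$ is
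$$\frac{\vartheta(t)}{2\pi}\int_\delta^\infty\frac{b\,e^{i\lambda y}\,\Theta_{t,x}}{\lambda-\lambda_j}\,e^{it(\lambda^2-2\lambda_j\lambda)}\,d\lambda=o(1).$$
Hence $(y+\gamma_j)\phi_j(t,x)\to1$. So (8.1) holds pointwise. Both sides have squared norm $2\pi|\lambda_j|$, so it holds in $L^2$.

*Proof of (8.2).* By density we may take $f\in C_c^\infty(0,\infty)$. Fix $\lambda_0>0$ and put
$$x=-2t\lambda_0,\qquad e_t(\lambda)=e^{it(\lambda-\lambda_0)^2},\qquad\zeta=\vartheta(t)e^{-it\lambda_0^2},\qquad\Theta=\Theta_{t,x}.$$
We claim that
$$\Theta(\lambda_0)-g(t,x)=\frac{\bar\zeta}{2\pi}\int_{\lambda_0}^\infty\frac{\bar b\,\bar e_t}{\lambda}\,m_-\,d\lambda\longrightarrow0.\tag{8.3}$$
The equality is (4.1) together with (4.3). On $[\lambda_0,\infty)$, split (3.5) as
$$m_-=m_0-i\zeta\,\Pi_-(e_tF),\qquad F=1_{\lambda>\lambda_0/2}\,b\,\Theta.$$
The function $m_0$ and its derivative are bounded there, uniformly in $t$. So the functions $\bar bm_0/\lambda$ are precompact in $L^1(\lambda_0,\infty)$, and $m_0$ contributes $o(1)$ to (8.3).

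The functions $F$ are precompact in $L^2$. It is thus enough to show that $\|\Pi_-(e_tF)\|_{L^2(\lambda_0,\infty)}\to0$ for a fixed $F\in C_c^\infty$ supported on one side of $\lambda_0$. If the support lies to the right, nonstationary phase gives $\Pi_-(e_tF)\to0$. If it lies to the left, it gives $\Pi(e_tF)\to0$, and $\Pi_-(e_tF)=-\Pi(e_tF)$ on $(\lambda_0,\infty)$. This proves (8.3).

Next put $w(t)=W_t(e^{it\lambda^2}f)$ and
$$\Phi_t(\lambda)=\int_{-\infty}^{\sqrt t(\lambda-\lambda_0)}e^{is^2}ds.$$
These functions are uniformly bounded and converge a.e. to $\sqrt\pi e^{i\pi/4}1_{\lambda>\lambda_0}$. Since $(f\Theta)'$ is uniformly integrable,
$$2\pi\sqrt t\,e^{it\lambda_0^2}w(t,x)=-\int\Phi_t\,(f\Theta)'\,d\lambda=\sqrt\pi e^{i\pi/4}f(\lambda_0)\Theta(\lambda_0)+o(1).$$
With (8.3), this gives
$$\sqrt{2t}\,e^{it\lambda_0^2}\,(\bar gw)(t,-2t\lambda_0)\to(2\pi)^{-1/2}e^{i\pi/4}f(\lambda_0)\qquad(\lambda_0>0).$$
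As a function of $\lambda_0\in\mathbb R$, the left side has squared norm $\|f\|^2/2\pi$. So does the right side, extended by zero. Hence the convergence holds in $L^2(\mathbb R)$.

The same statement for $u=0$ concerns $e^{itD^2}\check f$. Subtracting the two proves (8.2).

### (c) Generic failure of linear scattering

Let $\tau(\lambda)=p(-\infty)$, with $p$ as in §3 for the potential $u_0$. By (3.2), $\tau$ is unimodular. It is continuous in $(u_0,\lambda)$. For $f\in C_c^\infty(0,\infty)$, define continuous functions on $L^2_{\mathbb R}$ by
$$Z_t(u_0)=\langle e^{-itD^2}\Pi u(t),\check f\rangle,\qquad Z(u_0)=\tfrac1{2\pi}\langle\tau b,f\rangle .$$

For $u_0\in C_c^\infty$, [GGM, §§2–3] shows that $e^{-itD^2}\Pi u(t)$ converges weakly. The Fourier transform of the limit is the pairing of $u_0$ with the solution of (1.2) asymptotic to $e^{i\lambda x}$ at $-\infty$. That solution is $\overline{\tau g(-\infty)}\,\psi$. Hence $Z_t(u_0)\to g(-\infty)Z(u_0)$.

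For positive integers $n$ and $T$, consider the closed set
$$\{u_0:\ |Z|\ge2/n,\ \ |Z_t-Z_T|\le1/n\ \text{ for all }t\ge T\}.$$
Suppose it has an interior point $u_0$. The functional $\int_{-\infty}^0$ is unbounded in the $L^2$ norm. So $u_0$ is a limit of $C_c^\infty$ potentials with $g(-\infty)=1$, and also of ones with $g(-\infty)=-1$. It follows that $|Z_T(u_0)\mp Z(u_0)|\le1/n$ for both signs. This contradicts $|Z(u_0)|\ge2/n$. The set is therefore nowhere dense.

Let $f$ run over a countable set dense in $L^2(0,\infty)$. The resulting countably many nowhere dense sets contain every $u_0$ with $b\ne0$ for which the weak limit exists. The set $\{b=0\}$ is nowhere dense by Theorem 2. This proves (c). ∎
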